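\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{fct}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\td}{tr.deg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Irreducibility and algebraic independence of the motions of a heavy top}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We prove that the general solution of the Euler--Poisson equations of a heavy top has a closed form only in the cases of Euler, Lagrange and Kovalevskaya. A closed form may involve abelian functions, linear differential equations of any order and algebraic differential equations of order at most two. We also prove that, if the parameters of the top lie outside an algebraic hypersurface, then the permanent rotations are the only particular solutions in closed form. For such a top, the $3n$ components of the angular velocities of any $n$ distinct nonconstant solutions are algebraically independent over $\CC(t)$.
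\end{abstract}
\maketitle

\section{Introduction}

The classical problem of the heavy top asks for which bodies, and for which initial conditions, one can integrate in closed form the Euler--Poisson equations
\begin{equation}\label{EP}
\dot M=M\times\Omega+\gamma\times r,\qquad \dot\gamma=\gamma\times\Omega,\qquad M=I\Omega .
\end{equation}
Here $I=\operatorname{diag}(A,B,C)$, with $A,B,C>0$, is the inertia tensor, and $r\in\mathbb{R}^3$ is the centre of mass multiplied by the weight. We write $J=I^{-1}=\operatorname{diag}(a_1,a_2,a_3)$, and $(\ ,\ )$ for the standard bilinear form on $\CC^3$. The equations have the first integrals
\[
H=\tfrac12(M,JM)+(r,\gamma),\qquad L=(M,\gamma),\qquad \Gamma=(\gamma,\gamma).
\]
A \emph{motion} is a solution $x=(M,\gamma)$ with $\Gamma=1$, holomorphic on a disc; it need not be real. We say that it has a \emph{closed form} if its coordinates lie in the top field of a tower of differential fields
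\begin{equation}\label{tower}
\CC=K_0\subset K_1\subset\dots\subset K_N
\end{equation}
in which each step is strongly normal or has transcendence degree at most $2$. This covers Umemura's classical functions \cite{Ume}, which are built from algebraic operations, quadratures, linear differential equations and abelian functions. It also allows one to solve arbitrary algebraic differential equations of order one or two along the way, for instance the Painlev\'e equations.

The general motion has a closed form in the cases of Euler ($r=0$), Lagrange ($A=B$, $r_1=r_2=0$) and Kovalevskaya ($A=B=2C$, $r_3=0$), up to the choice of principal axes. By the work of Kovalevskaya \cite{Kow} and Lyapunov, no other top has a single-valued general solution. No other top has a fourth algebraic integral (Husson \cite{Hus}), or even a fourth meromorphic one (Ziglin \cite{Zig1,Zig2}, see also \cite{MP}). These results do not exclude closed forms, since linear equations already have multivalued solutions and in general no algebraic integrals. Nor do they exclude particular solutions in closed form, and many have been found, by Hess, Bobylev, Steklov, Goryachev, Chaplygin, Grioli and others (see \cite{GKS}). All of these require relations among the parameters, except for the constant solutions, which are Staude's permanent rotations \cite{Sta}. The complex singularities of the solutions, and the entire solutions, were studied by Belyaev \cite{Bel1,Bel2}.

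In this paper we solve the problem for the general motion of every top, and for every motion of the general top. We show that outside the three classical cases the general motion has no closed form (Theorem \ref{general}). We then show that there is a nonzero polynomial $\Delta\in\QQ[A,B,C,r]$ such that, when $\Delta\neq0$, no nonconstant motion has a closed form (Theorem \ref{particular}). For these tops, any distinct nonconstant motions $x_1,\dots,x_n$ satisfy $\td_{\CC(t)}\CC(t)(x_1,\dots,x_n)=3n$ (Theorem \ref{independence}). This is the analogue of the independence theorems for the generic Painlev\'e transcendents \cite{Nis,NP,Nag}. The polynomial $\Delta$ is specified by the conditions of Lemma \ref{Delta}; we do not expand it, and we do not classify the particular solutions when $\Delta=0$.

Let us sketch the proof when $A,B,C$ are distinct. The main point is that a motion which is Zariski dense in its level set has minimal type, in the sense of model theory. If this failed, the level set would carry an invariant web or a rational time form. A scaling specializes that structure to a free top, where it must also be preserved by the first-order monodromy caused by gravity. We show that this is impossible. Next, an analysis of the poles shows that for a general top every nonconstant motion is dense. Finally, an algebraic relation between two motions is shown to be unramified, then rational, and then trivial.

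Several ingredients come from earlier work. Scalings of \eqref{EP} go back to Husson \cite{Hus}, and the use of Melnikov integrals around complex poles to Ziglin \cite{Zig1}. The integrality condition in Section \ref{sym} is the one found by Kozlov and Treshchev \cite{KT} for systems with exponential interaction. Jaoui \cite{Jao} proves minimality by excluding invariant foliations. Specialization of parameters is used for the Painlev\'e equations in \cite{NP,Nag,CD}, and the control of ramification by Puiseux expansions is the method of Nishioka \cite{Nis} and Nagloo \cite{Nag}.

Section 2 contains a criterion for minimality and its behaviour under specialization. We apply it to the general motion in Section 3. Particular solutions are treated in Section 4 and algebraic independence in Section 5.

\section{A criterion for minimality}

We use the basic model theory of differentially closed fields, with \cite{Pil} as a reference for stability theory. All differential fields lie in a large saturated model of $DCF_0$ and contain $\CC$ as a field of constants.

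Let $X$ be an irreducible complex threefold with a nonzero rational vector field $v$. A solution $x$ of $(X,v)$ is \emph{dense} if $\td_\CC\CC(x)=3$, that is, if it realizes the generic type. It is \emph{minimal} if moreover $\td_KK(x)\in\{0,3\}$ for every differential field $K$.

\begin{lem}\label{closed}
Let $x_1,\dots,x_n$ be minimal solutions of such systems. For any tower \eqref{tower}, the tuple $(x_1,\dots,x_n)$ has the same transcendence degree over $K_N$ as over $\CC$. In particular a minimal solution has no closed form.
\end{lem}
\begin{proof}
Over any differential field the transcendence degree of the tuple is a multiple of $3$. So it is unchanged by an extension of transcendence degree at most $2$. If $K'/K$ is strongly normal, there is $F\supset K$, independent from $K'(x_1,\dots,x_n)$ over $K$, such that $FK'$ is generated over $F$ by finitely many constants. Passing from $K$ to $F$ changes nothing, and the constants can be adjoined one at a time.
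\end{proof}

\begin{fct}\label{MT}
(1) (\cite[Theorem 1.3]{JM}) Suppose that $\CC(X)^{alg}$ has no differential subfield of transcendence degree $1$ or $2$ over $\CC$. Then either the dense solutions are minimal, or $(X,v)$ is a generically finite cover of a translation invariant vector field on an abelian variety.

(2) A minimal type over $\CC$ of order greater than one is geometrically trivial (see \cite[\S5]{CFN} and \cite[\S3]{FJM}). Nonorthogonal trivial minimal types over $\CC$ have interalgebraic realizations \cite[Corollary 2.5.5]{Pil}. Hence minimal solutions which are pairwise independent over $\CC$ are independent over $\CC$.
\end{fct}

By a \emph{web} we mean a nonzero rational symmetric differential $\Theta$ of positive degree whose contraction with $v$ is zero. At a general point it defines finitely many planes containing $v$. A vector field \emph{preserves} the web if the Lie derivative of $\Theta$ along it is proportional to $\Theta$, and the web is \emph{invariant} if $v$ preserves it. A \emph{time form} is a closed rational $1$-form $\eta$ with $\eta(v)=1$. We call $(X,v)$ \emph{special} if it has an invariant web or a time form.

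\begin{prop}\label{criterion}
If $(X,v)$ is not special, then it has no nonconstant rational first integral and its dense solutions are minimal.
\end{prop}
\begin{proof}
Let $F\subset\CC(X)^{alg}$ be a differential subfield of transcendence degree $1$ or $2$. If $F$ contains a constant $f\notin\CC$, put $\theta=df$. If it does not, and has transcendence degree $2$, let $\theta$ span the kernel of contraction with $v$ in $\Omega_{F/\CC}$. In both cases the Lie derivative of $\theta$ along $v$ is proportional to $\theta$, so the product of the conjugates of $\theta$ is an invariant web. In the remaining case take $f\in F\setminus\CC$. The form $df/v(f)$ is closed, and the average of its conjugates is a time form.

So there is no such $F$, and Fact \ref{MT}(1) applies. In its second alternative, a suitable invariant $1$-form on the abelian variety pulls back to a time form.
\end{proof}

We now let the system vary. Let $Z$ be a smooth Poisson variety and let $H_\ep=H_0+\ep^kH_1+O(\ep^{k+1})$ be a polynomial family of Hamiltonians, with vector fields $v_\ep$. Let $\mathcal X\subset Z\times\CC$ be a variety whose fibres $X_\ep$ are threefolds invariant under $v_\ep$. Assume that $X_0$ is irreducible, that $v_0$ is nonzero on it, and that $\mathcal X\to\CC$ is smooth at its general point.

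Let $c$ be a closed path in the $t$-plane based at $0$. Suppose that all solutions of $v_0$ starting in some open set $U\subset Z$, which meets $X_0$, can be continued along $c$ and return to their initial values. We then call $F=\oint_cH_1\,dt$, computed along these solutions, a \emph{Melnikov function} on $U$.

\begin{lem}\label{special}
Suppose that $X_\ep$ is irreducible and special for some $\ep$ transcendental over a field of definition $k_0$ of the family. Then either $X_0$ has a time form, or it has an invariant web which is preserved by the Hamiltonian field of every Melnikov function.
\end{lem}
\begin{proof}
In bounded degree, being an invariant web or a time form is a constructible condition on the coefficients. So the web or form can be chosen over $k_0(\ep)^{alg}$. Writing $\ep=\delta^N$, we get a family of them which is meromorphic in $\delta$ near $0$. Multiply it by the power of $\delta$ which makes it regular and nonzero at the general point of $X_0$, and call the result $\Theta_\delta$.

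For a family of webs, $\Theta_0$ is an invariant web. For a family of time forms the exponent of $\delta$ is nonnegative. If it is zero, $\Theta_0$ is a time form. If it is positive, $\Theta_0$ is closed and kills $v_0$, so it is again an invariant web.

In all cases the flow of $v_\ep$ preserves $\Theta_\delta$ up to a factor. The flow along $c$ is a map $\Phi_\ep$ on $U$ which preserves $X_\ep$. By variation of constants, $\Phi_\ep=\mathrm{id}+\ep^kV+O(\ep^{k+1})$, where $V$ is the Hamiltonian field of $F$. Since $\ep^{-k}(\Phi_\ep^*\Theta_\delta-\Theta_\delta)$ is proportional to $\Theta_\delta$, letting $\delta\to0$ shows that $V$ preserves $\Theta_0$.
\end{proof}

In our applications $X_0$ is an energy level in a symplectic leaf of dimension $4$. A local transversal $\Sigma$ to $v_0$ in $X_0$ is then a symplectic surface, and the web induces finitely many direction fields on it. They are preserved by the Hamiltonian fields of the restrictions $F|_\Sigma$, and so by those of their linear combinations and Poisson brackets. The contradiction will come from the next lemma.

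\begin{lem}\label{three}
Let $\Sigma$ have coordinates $p,P$, with $P\ne0$, in which the symplectic form is a constant multiple of $dp\wedge dP/P$. If $f_1,f_2,f_3$ are linearly independent holomorphic functions of $p$, then no web on $\Sigma$ is preserved by the Hamiltonian fields of all three functions $f_i(p)P$.
\end{lem}
\begin{proof}
The field of $fP$ is a constant multiple of $f'P^2\partial_P-fP\partial_p$. For general $p_0$ the Wronskian is nonzero, so some combination $f$ of the $f_i$ has $f(p_0)=f'(p_0)=0\neq f''(p_0)$. Its field vanishes along $p=p_0$, with a nilpotent linear part whose only eigendirection is $\partial_P$. So the web is the foliation $p=\text{const}$. The field of $f_1P$ does not preserve this foliation.
\end{proof}

\section{The general motion}

From now on $r\ne0$, $v$ is the vector field \eqref{EP}, and
\[
X_{h,l}=\{H=h,\ L=l,\ \Gamma=1\}\subset\CC^6 .
\]
Recall that $v$ is Hamiltonian for the Lie--Poisson bracket of $\mathfrak e(3)$, with Casimirs $L$ and $\Gamma$. It is homogeneous of weight $1$ if $M$ and $\gamma$ are given the weights $1$ and $2$.

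The fibres of the projection of $X_{h,l}$ to the quadric $\Gamma=1$ are affine conics. When $(I\gamma,\gamma)\neq0$, the fibre can be written as
\begin{equation}\label{conic}
\xi_1\xi_2=W(\gamma),\qquad W(\gamma)=h-(r,\gamma)-\frac{l^2}{2(I\gamma,\gamma)} .
\end{equation}
The odd part of $W$ is nonzero, so the general fibre is smooth and $X_{h,l}$ is an irreducible threefold.

\subsection{Distinct moments of inertia.}

Assume that $A,B,C$ are distinct. We first recall some properties of the free top $\dot M=M\times JM$. There are four nonzero vectors $m$ with
\begin{equation}\label{first}
m\times Jm=-m .
\end{equation}
One lies on each of the four lines $(m,m)=(m,Jm)=0$. They satisfy
\[
m_1^2:m_2^2:m_3^2=(a_2-a_3):(a_3-a_1):(a_1-a_2),
\]
and they are obtained from one another by even sign changes, so they span $\CC^3$. The skew operator $\psi\mapsto\psi\times Jm$ has eigenvalues $-1,0,1$. Corresponding eigenvectors are $m$, $Jm$ and a vector $m'$, with $(Jm,Jm)=-1$ and $(m,m')\neq0$.

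Write $G^2=(M,M)$. If $G\neq0$ and $(M,JM)/G^2$ is close to $0$, then $M(t)$ is an elliptic function with simple poles, whose residues are these four vectors.

\begin{lem}\label{Poisson}
For such an $M(t)$, all solutions of $\dot\psi=\psi\times JM$ are meromorphic. Those orthogonal to $M$ have a basis $\psi_\pm$ with $\psi_\pm\times M=\pm iG\psi_\pm$. Moreover:
\begin{enumerate}
\item at a pole of $M$ with residue $m$, each of $\psi_\pm$ has a simple pole whose residue is a nonzero multiple of $m$;
\item if $(M,JM)=0$, some period of $M$ multiplies $\psi_\pm$ by $\varrho^{\pm1}$, where $\varrho>0$ and $\varrho\neq1$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $\psi\mapsto\psi\times M$ acts on solutions with the distinct eigenvalues $0,\pm iG$, and this gives a basis $M,\psi_+,\psi_-$. A pole of $M$, say $t=0$, is a regular singular point with exponents $-1,0,1$. Each $\psi_\pm$ spans a single-valued line, so it is $t^e$ times a nonvanishing holomorphic vector, with $e\in\{-1,0,1\}$. As $(\psi_\pm,\psi_\pm)=0$ we have $e\neq0$, and as $(\psi_\pm,M)=0$ we have $e\neq1$. This proves all but (2).

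For (2) we may assume that $G=1$ and $a_1<a_2<a_3$. Then $\psi_\pm$ is proportional to $e_3-M_3M\pm iM\times e_3$, and its third coordinate has logarithmic derivative
\[
\frac12\frac{d}{dt}\log(1-M_3^2)\mp\frac{ia_3M_3^2}{1-M_3^2}.
\]
Consider the loop in the orbit on which $(M_1,M_2)$ describes the real ellipse $(a_3-a_1)M_1^2+(a_3-a_2)M_2^2=a_3$ and $M_3\in i\mathbb{R}_{>0}$. On this loop $M_3^2<0$, and $dt$ is purely imaginary and nowhere zero. So the first term integrates to $0$ and the second to a nonzero real number.
\end{proof}

\begin{prop}\label{asym}
If $A,B,C$ are distinct and $r\neq0$, then no level $X_{h,l}$ is special.
\end{prop}
\begin{proof}
Put $H_\ep=\frac12(M,JM)+\ep^2(r,\gamma)$ and $X_\ep=\{H_\ep=\ep^2h,\ L=\ep l,\ \Gamma=1\}$. For $\ep\neq0$ the map $M\mapsto\ep M$ identifies $X_{h,l}$ with $X_\ep$, up to a rescaling of time. The fibre $X_0$ is an irreducible, generically reduced conic bundle over the cone $(M,JM)=0$. So it is enough to rule out the two conclusions of Lemma \ref{special}. We use two symmetries of $X_0$: the scaling of $M$ and, after adjoining $G$, the rotation of $\gamma$ about $M$. The latter is the Hamiltonian flow of $G$ and commutes with $v_0$.

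\smallskip\noindent{\bf Claim 1:} $X_0$ has no time form.

\noindent\emph{Proof:} Pull a time form back by $M\mapsto\lambda M$ and expand in Laurent series in $\lambda$. The coefficient of $\lambda^{-1}$ is a time form which is homogeneous of degree $-1$. By Cartan's formula it is $dT$ for a rational function $T$, and $v_0(T)=1$. Expanding $T$ in the same way under the rotations and taking the invariant term, we may assume that $T$ is a rational function of $M$ and $G$. Along a general orbit $T$ is then an elliptic function with derivative $1$, which is absurd.

\smallskip\noindent{\bf Claim 2:} No invariant web on $X_0$ is preserved by the fields of all the Melnikov functions.

\noindent\emph{Proof:} Apply scalings, and rotations through an angle $\varphi$, to a general point of $X_0$. This gives a transversal with coordinates $p=G$ and $P=e^{i\varphi}$ as in Lemma \ref{three}. Choose a pole of $M$ whose residue satisfies $(r,m)\neq0$. By Lemma \ref{Poisson}, a loop around this pole defines a Melnikov function $\oint(r,\gamma)dt$. It is homogeneous of degree $-1$ in $M$. Decomposing $\gamma$ along $\psi_\pm$, we see that it equals
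\[
c_+P/p+c_-P^{-1}/p,\qquad c_+c_-\neq0 .
\]
Translating the pole by the period in Lemma \ref{Poisson}(2) multiplies the two terms by different constants. So the web is preserved by the fields of $P/p$ and $P^{-1}/p$ separately. Their bracket is a nonzero multiple of $p^{-3}$. Bracketing $P/p$ with $p^{-3}$ once and twice gives nonzero multiples of $P/p^5$ and $P/p^9$. This contradicts Lemma \ref{three}.
\end{proof}

\subsection{Two equal moments of inertia.}\label{sym}

Suppose that $A=B$ and that we are not in the case of Lagrange. After a rotation and a rescaling we may assume that $A=B=1$ and $r=(2,0,r_3)$. Put $a=1/C$ and $b=a-1\neq0$. In this subsection we use the variables
\[
u=\gamma_1+i\gamma_2,\qquad z=M_3,\qquad q=z-\frac{(M_1+iM_2)\gamma_3}{u},\qquad p=q-z .
\]
The functions $(q,z,u,\gamma_3)$ identify the part $u\gamma_3\neq0$ of each symplectic leaf with $Z=\CC^2\times(\CC^*)^2$. After multiplying the bracket by a constant, their only nonzero brackets are
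\[
\{q,u\}=\{z,u\}=u,\qquad\{q,\gamma_3\}=\gamma_3 .
\]
Eliminating $\gamma_1-i\gamma_2$ and $M_1-iM_2$ by means of $\Gamma$ and $L$ gives
\begin{equation}\label{toda}
H=H_0+r_3\gamma_3-\frac{\gamma_3^2}{u}-\frac{Lp}{\gamma_3}+\frac{\Gamma}{u}-\frac{\Gamma p^2}{2\gamma_3^2},
\qquad H_0=\tfrac12(q^2+bz^2)+u .
\end{equation}

\begin{prop}\label{symprop}
Suppose that $A=B$ and that the top is not that of Euler, Lagrange or Kovalevskaya. If $h,l$ are algebraically independent over $\QQ(A,B,C,r)$, then $X_{h,l}$ is not special.
\end{prop}
\begin{proof}
Suppose that it is special. By homogeneity and by applying automorphisms of $\CC$, so is every level on which the values of $H,L,\Gamma$ are algebraically independent over the parameters. Fix such values $h_0,l_0,g_0$. Consider the levels $(h_0,\ep^dl_0,\ep^5g_0)$, and make the canonical substitution $\gamma_3\mapsto\ep\gamma_3$. By \eqref{toda} we obtain the family $X_\ep=\{H_\ep=h_0\}\subset Z$, where
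\[
H_\ep=H_0+\ep r_3\gamma_3-\ep^2\gamma_3^2/u-\ep^{d-1}l_0p/\gamma_3+O(\ep^3).
\]
We choose $d$ according to the table, which also lists the leading perturbation $H_1$ and two numbers $j,n$ used below.
\[
\begin{array}{l|c|c|c|c}
 & d & H_1 & j & n\\ \hline
r_3\neq0 & 4 & r_3\gamma_3 & 1 & 2/a\\
r_3=0,\ a\neq2,4 & 4 & -\gamma_3^2/u & 2 & 4/a-2\\
r_3=0,\ a=4 & 2 & -l_0p/\gamma_3 & -1 & -1/2
\end{array}
\]
The omitted case $r_3=0$, $a=2$ is Kovalevskaya's. In each row $n\notin\{0,-1,-2,\dots\}$. The fibre $X_0$ is smooth and irreducible, so Lemma \ref{special} applies.

With $y=q+bz$, the equations on $X_0$ are $\dot q=\dot z=-u$, $\dot u=yu$, $\dot\gamma_3=q\gamma_3$. Thus $p$ is constant, and the general solution is
\[
y=-2\lambda\coth s,\qquad u=-\frac{2\lambda^2}{a\sinh^2s},\qquad \gamma_3=c\,e^{\nu s}(\sinh s)^{-2/a},
\]
where $s=\lambda(t-t_0)$, $4\lambda^2=2ah_0-bp^2$ and $\nu=bp/(a\lambda)$. Since $bh_0\neq0$, $\nu$ is a nonconstant function of $p$.

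\smallskip\noindent{\bf Claim 1:} $X_0$ has no time form.

\noindent\emph{Proof:} The term of degree $0$ in $\gamma_3$ of a time form is again a time form. Being closed, it equals $c_1d\gamma_3/\gamma_3+\xi$, where $c_1$ is constant and $\xi$ is a closed rational form on the $(q,z)$-plane. Let $c_2\in\CC$ be the residue of $\xi$ along the smooth conic $q^2+bz^2=2h_0$, which is where $u$ vanishes. On a general line $p=\text{const}$ we have $dt=du/(yu)$ and $dt=c_1q\,dt+\xi$. Taking residues gives $1=c_1q+c_2y$ on the conic. This is impossible, since the conic is not contained in a line.

\smallskip\noindent{\bf Claim 2:} No invariant web on $X_0$ is preserved by the fields of all the Melnikov functions.

\noindent\emph{Proof:} A transversal $u=\text{const}$ has coordinates $p$ and $P=\gamma_3^j$ as in Lemma \ref{three}. Along the solution starting at $(p,P)$, the function $H_1$ is the product of $P$, a nonzero function of $p$, and $e^{\mu s}(\sinh s)^{-n}$, where $\mu=j\nu$. The solutions return to their initial values along a figure eight around $s=k\pi i$ and $s=(k+1)\pi i$. Along this contour
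\[
\oint e^{\mu s}(\sinh s)^{-n}ds=\frac{c_{k,n}\,e^{(k+1/2)\pi i\mu}}{\boldsymbol\Gamma(n)\,\boldsymbol\Gamma\!\left(1-\frac{n+\mu}2\right)\boldsymbol\Gamma\!\left(1-\frac{n-\mu}2\right)},\qquad c_{k,n}\neq0,
\]
with $\boldsymbol\Gamma$ denoting Euler's function. For $\operatorname{Re}n<1$ this follows by collapsing the contour and using Cauchy's formula for $\int_0^\pi e^{i\mu\theta}(\sin\theta)^{-n}d\theta$. It holds for all $n$ by analytic continuation.

As $1/\boldsymbol\Gamma(n)\neq0$, we obtain, up to nonzero constants, Melnikov functions $f(p)e^{k\pi i\mu(p)}P$ for $k=0,1,2$, with $f\neq0$. They are linearly independent because $\mu$ is not constant. This contradicts Lemma \ref{three}.
\end{proof}

We can now prove our first main result.

\begin{thm}\label{general}
Let $x$ be a motion whose initial value has transcendence degree $5$ over $\QQ(A,B,C,r)$, as is the case for almost every real initial value. Then $x$ has a closed form if and only if the top is that of Euler, Lagrange or Kovalevskaya. For every other top, $x$ is minimal.
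\end{thm}
\begin{proof}
In the three classical cases the fourth integral gives $\td_\CC\CC(x)\leq2$. Otherwise, the level $X_{h,l}$ containing $x$ is not special, by Proposition \ref{asym} or \ref{symprop}. The motion $x$ is a generic point of this level over $k_0=\QQ(A,B,C,r,h,l)^{alg}$, because its initial value is. By Proposition \ref{criterion} the constants of $k_0(x)$ are $k_0$, so $k_0(x)$ is linearly disjoint from $\CC$ over $k_0$. Hence $x$ is dense, and therefore minimal. Lemma \ref{closed} completes the proof.
\end{proof}

\section{Particular solutions}

In this section and the next, $A,B,C$ are distinct and $r_1r_2r_3\neq0$. In other words, the centre of mass lies in no principal plane. We write $X=X_{h,l}$, with $h,l$ arbitrary. By Propositions \ref{criterion} and \ref{asym} the dense motions are minimal, so what remains is to exclude invariant surfaces and curves in $X$.

For $D=I$ or $D=J$ we have
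\begin{equation}\label{real}
y\neq0,\quad(y,y)=(y,Dy)=0\quad\Longrightarrow\quad(r,y)\neq0 .
\end{equation}
Indeed, up to a scalar, two coordinates of $y$ are real and the third is imaginary and nonzero.

Let $Y=\{H=L=\Gamma=0\}$. Its part $\gamma=0$ has dimension $2$, and the rest is a conic bundle as in \eqref{conic}. So $Y$ is a reduced and irreducible complete intersection.

\begin{lem}\label{cone}
On $Y$, the field $v$ vanishes only at the origin, and the singular locus is $\gamma=0$. The level $X$ has finitely many equilibria, is smooth elsewhere, and is normal.
\end{lem}
\begin{proof}
Take a zero of $v$ in $Y$. If $\gamma=0$, then $M$ lies on an axis and $H=0$ gives $M=0$. If $\gamma\neq0$, then $\Omega=c\gamma$, and $c\neq0$ because the null vector $\gamma$ is not parallel to $r$. Now $L=H=0$ gives $(I\gamma,\gamma)=(r,\gamma)=0$, contradicting \eqref{real}.

An unbounded sequence of equilibria in $X$ could be rescaled to converge to a nonzero equilibrium in $Y$. So the equilibria in $X$ form a bounded algebraic set, which is finite. Finally, where $\gamma\neq0$, the differentials of $H,L,\Gamma$ are dependent exactly at the zeros of $v$, while $d\Gamma=0$ where $\gamma=0$.
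\end{proof}

Following Kovalevskaya, we consider the nonzero pairs $(m,g)$ such that $(m/t,g/t^2)$ solves \eqref{EP}, and call them \emph{balances}. A Puiseux solution \emph{has balance} $(m,g)$ if $(tM,t^2\gamma)\to(m,g)$ as $t\to0$. A balance is of the \emph{first kind} if $g=0$, so that \eqref{first} holds, and of the \emph{second kind} otherwise.

\subsection{Invariant surfaces.}

\begin{lem}\label{log}
A Puiseux solution with a balance of the first kind and with $\gamma\not\equiv0$ has $\Gamma=0$ and $L\neq0$. In particular it lies neither in $X$ nor in $Y$.
\end{lem}
\begin{proof}
The leading term of $\gamma$ is $cm/t$, $cJm$ or $cm't$, with $c\neq0$. The third possibility gives the conclusion. To exclude the others, put $N=M\times\gamma$, so that
\[
\tfrac{d}{dt}(M,M)=2(r,N),\qquad\dot N=N\times\Omega+\Gamma r-(r,\gamma)\gamma .
\]
Note that $(r,m)\neq0$ by \eqref{real}. In the second case $N=-cm/t+\cdots$, and the derivative of $(M,M)$ has a nonzero residue, which is impossible. In the first case the equation for $N$ forbids a leading exponent below $-1$. The coefficient $N_0$ of $1/t$ then satisfies $N_0+N_0\times Jm=c^2(r,m)m$. But the operator on the left is diagonalizable and kills $m$, so $m$ is not in its image.
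\end{proof}

\begin{prop}\label{surfaces}
$X$ contains no invariant algebraic surface.
\end{prop}
\begin{proof}
Let $S$ be an irreducible invariant surface. Let $S_0$ be the fibre over $s=0$ of the closure of $\{(sM,s^2\gamma,s):(M,\gamma)\in S,\ s\neq0\}$. It is a homogeneous invariant subset of $Y$, of pure dimension $2$.

\smallskip\noindent{\bf Claim:} $S_0$ is the cone $\{\gamma=0,\ (M,JM)=0\}$.

\noindent\emph{Proof:} Suppose that $\gamma\not\equiv0$ on a component $S_1$ of $S_0$. Assume first that $S_1$ meets $\gamma=0$ away from the origin. The intersection is a union of invariant lines, so it contains a balance $(m,0)$. Parametrize a branch of $S_1$ there as $(\lambda m(\tau),\lambda^2g(\tau))$, with $m(0)=m$, $m_1(\tau)$ constant, and $g(\tau)$ of order $k\geq1$. The equations take the form $\dot\lambda=\lambda^2\beta(\tau)$, $\dot\tau=\lambda\alpha(\tau)$, where $\beta(0)=-1$ and
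\[
\alpha\,dg/d\tau=g\times Jm(\tau)-2\beta g .
\]
Comparing leading terms gives $\alpha=\kappa\tau+\cdots$ with $k\kappa\in\{1,2,3\}$. Integration then gives $\lambda=\tau^{-1/\kappa}(1+\cdots)$ and $t=\tau^{1/\kappa}(1+\cdots)$. This is a Puiseux solution in $Y$ which contradicts Lemma \ref{log}.

So $\gamma\neq0$ on $S_1\setminus\{0\}$. If $\gamma\neq0$ is null and $(M,\gamma)=0$, there is a unique vector $n$ with
\[
M_iM_j=\gamma_in_j+n_i\gamma_j-(\gamma,n)\delta_{ij},
\]
and it is null. To check this, take $\gamma=(1,i,0)$ and $M=c_1\gamma+c_2e_3$, for which $n=\frac12(c_1^2-c_2^2,\ i(c_1^2+c_2^2),\ 2c_1c_2)$. The vector $n$ is regular of weight $0$, so it is constant on the projective curve $(S_1\setminus\{0\})/\CC^*$. Then $\gamma$ determines $M$ up to sign on $S_1$, and so $\gamma$ ranges over a dense subset of the null cone. The equation $H=0$ reads $(\gamma,(2J-\tr J)n+2r)=0$, whence $(2J-\tr J)n=-2r$. Since $r_1r_2r_3\neq0$, the vector $n$ is real and nonzero. It cannot be null, and the claim follows.

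\smallskip
By the claim, $S$ is finite over the $(M_1,M_2)$-plane. Put $s=1/M_1$ and $\xi=M_2/M_1$, and expand the coordinates on $S$ in Puiseux series in $s$ with coefficients algebraic in $\xi$:
\[
M=s^{-1}\bar M(\xi)+\cdots,\qquad\gamma=s^{-d}\bar\gamma(\xi)+\cdots,\qquad\bar\gamma\neq0 .
\]
The claim gives $(\bar M,J\bar M)=0$ and $d<2$. From $\Gamma=1$ we get $d\geq0$, and then $L=l$ gives $(\bar M,\bar\gamma)=0$. Since $d<2$, the leading part of $v$ in the coordinates $s,\xi$ is the field of the free top on the cone $(M,JM)=0$. Hence $\psi=s^{-d}\bar\gamma(\xi)$ is an algebraic function on this cone which is orthogonal to $M$ and satisfies $\dot\psi=\psi\times JM$. On a general orbit it is a nonzero solution with finitely many translates under the periods. This contradicts Lemma \ref{Poisson}(2).
\end{proof}

\subsection{Balances of the second kind.}

Until the end of Lemma \ref{Delta} we allow all complex parameters with $A,B,C$ distinct and nonzero and $(r,r)\neq0$. Let $(m,g)$ be a balance with $g\neq0$, and put $w=Jm$. Then $w\times g=2g$, and there is a unique $f$ with $w\times f=-2f$ and $g\times f=w$. The only nonzero products in the basis $g,w,f$ are $(w,w)=-4$ and $(g,f)=-2$.

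Pairing the equation $-m=m\times w+g\times r$ with $g$ gives $(m,g)=0$. Using this equation and the symmetry of $I$, we can write
\begin{gather*}
m=Iw=\sigma w+\kappa g,\qquad Ig=\alpha g+\beta f,\qquad If=\mu g+\tfrac\kappa2w+\alpha f,\\
g\times r=(I-2\sigma)w,\qquad r=r_+g-\tfrac\kappa2w-\sigma f .
\end{gather*}
Here $(Ig,g)=-2\beta\neq0$, because $I$ has no null eigenvector. It follows that
\begin{equation}\label{octic}
w=-2\,\frac{g\times Ig}{(Ig,g)},\qquad\sigma=\tr I-\frac{(Ig,Ig)}{(Ig,g)},\qquad(r,(I-2\sigma)w)=0 .
\end{equation}
Conversely, a null direction $[g]$ with $(Ig,g)\neq0$ which satisfies \eqref{octic} gives exactly one balance, the scale of $g$ being fixed by $g\times r=(I-2\sigma)w$.

Multiplied by $(Ig,g)^2$, the last equation of \eqref{octic} is a quartic equation on the null conic. Let $\mathcal U$ be the Zariski open set of parameters for which it has eight distinct roots, all with $(Ig,g)\neq0$. Over $\mathcal U$ the balances of the second kind form an unramified covering of degree $8$. The equation is linear in $r$, so the covering is open in a vector bundle over the irreducible variety of pairs $(I,[g])$. Hence \emph{its monodromy is transitive}.

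Next consider a perturbation $(t^{k-1}\omega,t^{k-2}\chi)$ of $(\Omega,\gamma)=(w/t,g/t^2)$. The linearized equations are
\begin{equation}\label{lin}
(k-1)I\omega=I\omega\times w+m\times\omega+\chi\times r,\qquad(k-2)\chi=\chi\times w+g\times\omega .
\end{equation}
This is an eigenvalue problem in $k$ on $\CC^6$. Translation of time gives the eigenvalue $-1$. The differentials of $H,L,\Gamma$ are left eigenvectors for $2,3,4$.

To find the other two eigenvalues, denote coordinates in the basis $g,w,f$ by the subscripts $+,0,-$. Suppose that $\sigma\neq0$ and $k\neq-1,0,2,4$. The second equation gives
\begin{equation}\label{lin2}
\chi_-=0,\qquad k\chi_+=-2\omega_0,\qquad\omega_-=(k-2)\chi_0 ,
\end{equation}
and these also hold for $k=2$. The variation of $L$ is $l'=-2(\beta\omega_++\alpha\omega_-)-4\sigma\chi_0$. The three components of the first equation are then
\begin{gather*}
(k-3)l'=0,\qquad2\sigma(k+1)\omega_0=\kappa k(3-k)\chi_0,\\
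((k+1)\alpha-2\sigma)\omega_++\tfrac{(k+1)(k+2)}{k}\kappa\omega_0+(k+1)\mu\omega_-=2r_+\chi_0 .
\end{gather*}
So $(\omega,\chi)$ is determined by $\chi_0$ and $l'$. We substitute in the last equation, using $\tr I=2\alpha+\sigma$, $ABC=\sigma(\alpha^2-\beta\mu)+\beta\kappa^2/2$, $\det(I-\sigma)=\beta\kappa^2/2$ and $(r,r)=4\sigma r_+-\kappa^2$. The result is
\begin{equation}\label{mode}
ABC\,\bigl(\Lambda-k(k-1)\bigr)\chi_0=\tfrac12\sigma\bigl((k+1)\alpha-2\sigma\bigr)l',
\end{equation}
where
\begin{equation}\label{Lambda}
\Lambda=5+\frac{4\sigma^3-3(AB+BC+CA)\sigma+\frac14(r,r)(Ig,g)}{ABC}.
\end{equation}
The function $\Lambda$ is not constant, as the table below shows. So the two remaining eigenvalues are the roots of $k(k-1)=\Lambda$, for general parameters and then on all of $\mathcal U$ by continuity.

If $\sigma\neq0$ and $\Lambda\neq6$, there is a unique solution of \eqref{lin} with $k=3$ and $l'=1$. In terms of its Cartesian coordinates, define
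\[
R=2Bg_2\omega_2-m_2\chi_2 .
\]
This is a rational function on the covering, regular where $\sigma\neq0$ and $\Lambda\neq6$. We distinguish the eight balances by a superscript.

\begin{lem}\label{Delta}
There is a nonzero $\Delta\in\QQ[A,B,C,r]$ such that, if $\Delta\neq0$, then the parameters lie in $\mathcal U$, $r_1r_2r_3\neq0$, and:
\begin{enumerate}
\item the $\sigma^j$ are nonzero, and the $\Lambda^j$ are distinct and different from $6$;
\item $\sum_{j\in E}R^j\neq0$ for every nonempty $E\subset\{1,\dots,8\}$;
\item $\sum_{j\in E}w^j\neq0$ whenever $1\leq|E|\leq4$;
\item the numbers $r_1^4(a_2-a_3)^2$, $r_2^4(a_3-a_1)^2$, $r_3^4(a_1-a_2)^2$ are distinct.
\end{enumerate}
\end{lem}
\begin{proof}
Each condition defines a Zariski open set over $\QQ$, so we need only show that it is nonempty. This is clear for (4). For the others we work near the top $(A,B,C)=(12,15,5)$, $r=(1,0,0)$. It has the following balances.
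\[
\begin{array}{c|c|c|c|c}
 & w & g & \sigma & \Lambda\\ \hline
\text{(a)} & (0,\pm2i,0) & (30,0,\mp30i) & 15 & 6\\
\text{(b)} & (0,0,\pm2i) & (10,\pm10i,0) & 5 & 2/9\\
\text{(c)} & (w_1,w_2,w_3) & (12,7w_3,3w_2) & 6 & -12/25
\end{array}
\]
In row (c), $w_2^2=4/5$, $w_3^2=-108/35$ and $w_1=-\frac56w_2w_3$, which gives four balances. The quartic does not vanish where $(Ig,g)=0$, since there it is a nonzero multiple of $(Ig,Ig)g_2g_3$. So this top lies in $\mathcal U$. We use the names (a), (b), (c) for nearby tops as well.

(1) For $r=(1,0,\ep)$ the balances (a) keep the same $w$, and
\[
\tfrac14(r,r)(Ig,g)=B^2(A-C)\frac{1\pm i\ep}{1\mp i\ep}.
\]
So for small $\ep\neq0$ one of the $\Lambda^j$ differs from the seven others. Together with the table and transitivity of the monodromy, this gives (1) for general parameters.

(2) Suppose that a partial sum vanishes identically. Summing over the monodromy group gives $\sum_{j=1}^8R^j\equiv0$. Keep $r=(1,0,0)$ and vary $A,B,C$. The balances (a) have $\sigma=B$ and $\kappa=0$, so $\chi=\chi_0w$. By \eqref{mode} and \eqref{Lambda}, both have
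\[
R=\frac{4B^2(A+C-B)}{ABC(\Lambda-6)},\qquad\Lambda=\frac{2(2B-A)(B-C)}{AC}.
\]
This is unbounded near $(12,15,5)$, while the other six $R^j$ are regular there. We have a contradiction.

(3) Suppose that such a sum vanishes identically. By transitivity we may assume that $E$ contains a balance (a). At our chosen top, the imaginary parts of the second coordinates show that $E$ contains both. The table then shows that the rest of $E$ is empty or consists of the two balances (b). Now take $r=(1,\ep,0)$ with $\ep\neq0$ small. The balances (b) keep the same $w$, so the two balances (a) have opposite vectors $w$. Then $w$ and $Iw$ are both orthogonal to the two independent vectors $g$. So $w$ is an eigenvector of $I$, and must be $(0,\pm2i,0)$, with $\sigma=B$. This contradicts the last equation of \eqref{octic}.
\end{proof}

\subsection{Invariant curves.}

We return to real tops and assume that $\Delta\neq0$. No balance of the second kind is real, since $g$ is null. Conjugate balances have conjugate values of $\Lambda$, so Lemma \ref{Delta}(1) shows that \emph{no $\Lambda^j$ is real}.

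\begin{lem}\label{poles}
\begin{enumerate}
\item Let $x(\tau)$ be a convergent Laurent series with values in $X$, with a pole at $\tau=0$, whose image is tangent to $v$. Then $dt$ is holomorphic at $\tau=0$. As a Puiseux series in the primitive $t$ which vanishes there, $x$ has a balance of the second kind.
\item Each balance belongs to at most one Puiseux solution in $X$.
\item Every convergent Puiseux solution in $X$ is a Laurent series in $t$.
\item If such a solution has the $j$-th balance, then $\operatorname{Res}_{t=0}\gamma_2\,dM_2=lR^j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose $s=\tau^d$, with $d>0$, so that $(sM,s^2\gamma)$ has a nonzero limit. This limit lies in $Y$, so $v$ does not vanish at it. Comparing leading terms in $dx=v(x)dt$ gives $dt=(c+o(1))ds$ with $c\neq0$. Hence $dt$ is holomorphic and $x$ has a balance. It is of the second kind by Lemma \ref{log}.

(2) Take two different solutions with the same balance. The leading term of the difference of the series $(t\Omega,t^2\gamma)$ solves \eqref{lin} for some rational $k>0$. It is killed by the differentials of $H,L,\Gamma$. But the eigenvalues on their common kernel are $-1$ and two nonreal numbers.

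(3) A bounded solution is holomorphic in $t$, by uniqueness in Cauchy's theorem. An unbounded one equals all its conjugates over $\CC((t))$, by (1) and (2).

(4) Since $1$ is not an eigenvalue, $(t\Omega,t^2\gamma)$ has no term in $t$. So its coefficients of $t^2$ and $t^3$ solve \eqref{lin} with $k=2$ and $k=3$, the latter with $l'=l$. The formula now follows from the definition of $R$.
\end{proof}

\begin{prop}\label{curves}
If $\Delta\neq0$, then $X$ contains no invariant algebraic curve.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the smooth projective model of an irreducible invariant curve. By Lemma \ref{cone}, $v$ is not identically zero on it, so $dt$ is a meromorphic differential on $\mathcal C$. Wherever $dt$ is holomorphic, the coordinates are Laurent series in $t$ by Lemma \ref{poles}(3), and so $t$ is a local parameter. Thus $dt$ has no zeros and $\mathcal C$ has genus at most $1$. By Lemma \ref{poles}, the points at infinity have distinct balances. Let $E$ be the set of their indices.

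The form $\gamma_2\,dM_2$ has poles only at infinity, so $l\sum_{j\in E}R^j=0$. Lemma \ref{Delta}(2) gives $l=0$. Hence $\iota(M,\gamma)=(-M,\gamma)$ is an involution of $X$, and it reverses time. At a point at infinity, $\iota x(-t)$ and $x(t)$ have the same balance, so they are equal. Therefore $\iota$ induces a nontrivial involution of $\mathcal C$ which fixes every point at infinity.

If the genus is $1$, it follows that $|E|\leq4$. In this case $dt$ is holomorphic, so the residue theorem for $\Omega\,dt$ gives $\sum_{j\in E}w^j=0$. This contradicts Lemma \ref{Delta}(3).

If the genus is $0$, choose a coordinate $\xi$ with $\iota(\xi)=-\xi$ such that $\xi=0$ is a point at infinity, with balance $(Iw,g)$. We claim that $\Omega$ is a scalar function times $w$. It is odd in $\xi$ and has simple poles, so this is clear if $|E|=1$. Otherwise $\xi=\infty$ carries a second balance $(Iw',g')$, and $\Omega=cw/\xi+c'w'\xi$ with $cc'\neq0$. By \eqref{lin2} with $k=2$, the coefficient of $t$ in $\Omega$ at $\xi=0$ is orthogonal to $g$. This gives $(w',g)=0$, and likewise $(w,g')=0$. Thus $w$ and $w'$ are both orthogonal to the independent vectors $g,g'$, which proves the claim.

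Write $\Omega=\phi w$. Then $(\gamma,w)$ is constant, and $L=0$ gives $\sigma(\gamma,w)+\kappa(\gamma,g)=0$. We have $\kappa\neq0$, since otherwise $w$ would be a principal axis orthogonal to $r$. So $(\gamma,g)$ is constant. Its derivative is $2\phi\cdot(\gamma,g)$, so it is zero. As $\sigma\neq0$, also $(\gamma,w)=0$. Hence $\gamma$ is a multiple of $g$, contradicting $\Gamma=1$.
\end{proof}

\begin{thm}\label{particular}
Suppose that $\Delta(A,B,C,r)\neq0$. Then every nonconstant motion is minimal. In particular, the permanent rotations are the only motions with a closed form.
\end{thm}
\begin{proof}
The Zariski closure of a nonconstant motion is an irreducible invariant subvariety of its level, of positive dimension. By Propositions \ref{surfaces} and \ref{curves} the motion is dense. Now apply Propositions \ref{asym} and \ref{criterion}, and Lemma \ref{closed}.
\end{proof}

\section{Algebraic independence of the motions}

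\begin{thm}\label{independence}
Suppose that $\Delta(A,B,C,r)\neq0$, and let $x_1,\dots,x_n$ be distinct nonconstant motions on a common disc. Then $\td_KK(x_1,\dots,x_n)=3n$ for $K=\CC(t)$, and more generally for the top field $K$ of any tower \eqref{tower}.
\end{thm}

For a dense motion, $\gamma$ is algebraic over $\CC(\Omega)$ by the three first integrals. So the theorem says that the $3n$ components of the angular velocities are algebraically independent. The proof needs one topological lemma.

\begin{lem}\label{pi1}
The smooth locus $X^\circ$ of $X$ is simply connected.
\end{lem}
\begin{proof}
Let $f\colon V\to V'$ be a morphism of smooth connected varieties with connected general fibre $F$. Suppose that, outside a subset of codimension $2$ in $V'$, every fibre has a point at which $f$ is smooth. Then $\pi_1(F)\to\pi_1(V)\to\pi_1(V')$ is exact \cite[Lemma 1.5]{Nor}.

We apply this to the projection of $X^\circ$ to the simply connected quadric $\Gamma=1$. The fibres \eqref{conic} are reduced. Over the irreducible quartic curve $(I\gamma,\gamma)=0$, the general fibre is a parabola if $l\neq0$ and a pair of distinct lines if $l=0$. So $\pi_1(X^\circ)$ is generated by the loop in the general fibre $\CC^*$.

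The function $W$ vanishes along a curve on which $(I\gamma,\gamma)\not\equiv0$. This is clear if $l=0$. If $l\neq0$, it holds because the numerator of $W$ is nonconstant and the quadric has no nonconstant units. Over this curve the fibres have nodes, and all but finitely many of the nodes lie in $X^\circ$. The generating loop is the vanishing cycle of such a node, so it is trivial.
\end{proof}

\noindent\emph{Proof of Theorem \ref{independence}.}
By Theorem \ref{particular}, Lemma \ref{closed} and Fact \ref{MT}(2), it suffices to show that two nonconstant motions $x,x'$ which are dependent over $\CC$ are equal. By minimality they are interalgebraic. So $x'=\varphi(x)$, where $\varphi\colon X\to X'$ is a dominant multivalued algebraic map between their levels which commutes with $v$.

\smallskip\noindent{\bf Claim 1:} $\varphi$ is an isomorphism.

\noindent\emph{Proof:} Let $D\subset X$ be a prime divisor. By Proposition \ref{surfaces}, near a general point of $D$ there are coordinates $(\xi,t)$ with $D=\{t=0\}$ and $v=\partial_t$. A branch of $\varphi$ is a Puiseux series in $t$, and for each $\xi$ it is a solution in $X'$. There are at most eight unbounded such solutions, by Lemma \ref{poles}. So an unbounded branch would not depend on $\xi$, contradicting dominance. Hence every branch is bounded, and so holomorphic in $t$.

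Thus $\varphi$ has neither poles nor ramification in codimension one. By purity of the branch locus and Lemma \ref{pi1} it is single-valued, and by normality it is regular. The same holds for its inverse.

\smallskip\noindent{\bf Claim 2:} $M'=TM+b$ for a constant vector $b$ and an invertible matrix $T$ which permutes the four solutions of \eqref{first}.

\noindent\emph{Proof:} Filter $\CC[X]$ by weight. The graded ring is the domain $\CC[Y]$, and $v$ raises degrees by at most $1$. Let $d>0$ be the largest of the numbers $\deg M'_i$ and $\frac12\deg\gamma'_i$. The leading forms of $M'$ and $\gamma'$, in degrees $d$ and $2d$, define a nonzero map $Y\to Y$. By Lemma \ref{cone}, $v$ does not vanish identically on its image. So some $\dot M_i'$ has degree $2d$, or some $\dot\gamma_i'$ has degree $3d$. In either case $d\leq1$.

Hence $\varphi$ preserves the filtrations, and so does its inverse. It follows that $M'=TM+b$, and that $\varphi$ induces a graded automorphism of $Y$ commuting with $v$. This automorphism preserves the singular locus $\gamma=0$ and acts on it by $T$. So $T$ permutes the balances of the first kind.

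\smallskip
We can now conclude. Every solution satisfies $(r,\dot M)=Q(M)$, where $Q(M)=(r,M\times JM)$. This quadratic form is nondegenerate, because $r_1r_2r_3\neq0$ and the $a_i$ are distinct. Applying the identity to $M'$ gives
\[
Q(TM+b)=(T^{\top}r,M\times JM)+(\gamma,r\times T^{\top}r)\quad\text{on }X .
\]
The polynomials of weight at most $2$ which vanish on $X$ are the constant multiples of $H-h$. So $r\times T^{\top}r$ is a multiple of $r$, and is therefore zero. Thus $T^{\top}r=\lambda r$ and $Q(TM+b)=\lambda Q(M)$ identically, which forces $b=0$.

Fix a solution $m$ of \eqref{first}. By Claim 2, $T$ is a signed permutation in the coordinates $M_i/m_i$. The vector $(r_im_i)$ is an eigenvector of its transpose. By Lemma \ref{Delta}(4), the entries of this vector have distinct nonzero absolute values. So $T=\pm1$, and $T=1$ because $-m$ does not satisfy \eqref{first}.

Hence $M'=M$. By \eqref{EP} and the energy integral, $\gamma'=\gamma+cr$ for a constant $c$. Finally $\Gamma=1$ gives $2c(r,\gamma)+c^2(r,r)=0$ on $X$. So $c=0$ and $x'=x$.\qed

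\end{document}
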